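\documentclass[12pt,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Var}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}

\title{The Zassenhaus Conjectures for the integral group ring of $\PSL(2,q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Abstract:} Let $q$ be any prime power and let $G$ be $\PSL(2,q)$ or $\SL(2,q)$. We prove that every finite group of units of augmentation 1 in $\Z G$ is conjugate in $\Q G$ to a subgroup of $G$. So all three Zassenhaus Conjectures, and in particular the strong Sylow theorem, hold for these groups. The proof combines the HeLP-method with the cohomological variety of the double action module.

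\bigskip

For a finite group $G$ let $V(\Z G)$ be the group of units of augmentation 1 in the integral group ring $\Z G$. Elements or subgroups of $V(\Z G)$ are called rationally conjugate if they are conjugate under a unit of $\Q G$. The three Zassenhaus Conjectures state that torsion elements of $V(\Z G)$ (ZC1), subgroups of order $|G|$ (ZC2) and arbitrary finite subgroups (ZC3) are rationally conjugate into $G$. They hold for nilpotent groups \cite{Weiss}, but all of them fail in general, the first one by an example of F.~Eisele and L.~Margolis \cite{EM18}; see \cite{Survey} for a survey. The restriction of (ZC3) to subgroups of prime power order is known as the strong Sylow theorem.

Among the simple groups, most work has been done on $G=\PSL(2,q)$, where $q=p^f$. Building on M.~Hertweck's results \cite{Her07}, Margolis \cite{Mar16} treated units of prime power order prime to $p$ and deduced the strong Sylow theorem for $p=2$ and for $f=1$. Margolis, \'A.~del R\'io and M.~Serrano \cite{MRS} settled all units of order prime to $2p$, which gives (ZC1) when $q$ is a Fermat or Mersenne prime. These papers use the character-theoretic HeLP-method. It does not suffice for units of order $p$ when $p$ is odd and $f\geq3$ \cite{Mar16}, nor for units of order $2t$ with $t\geq5$ a prime different from $p$ \cite{RS17}. With the lattice method of A.~B\"achle and Margolis \cite{BM17}, Eisele and Margolis proved (ZC1) when $f\leq2$ and one of $(q\pm1)/4$ is a prime \cite{EM22}, and they excluded units of order $2p$ when $q\equiv\pm3 \bmod 8$ \cite{EM24}. For $\SL(2,p)$ and $\SL(2,p^2)$, (ZC1) is due to del R\'io and Serrano \cite{RS19}.

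Less is known on non-cyclic subgroups. (ZC3) holds for $\PSL(2,5)$ and $\SL(2,5)$ \cite{DJP} and for $\PSL(2,7)$ \cite{HHK}. Hertweck, C.~H\"ofert and W.~Kimmerle \cite{HHK} asked whether in $V(\Z\PSL(2,q))$ a unit of order divisible by $p$ has order $p$, whether units of order $p$ are rationally conjugate to group elements, and whether finite $p$-subgroups are abelian. The last question was answered for $f=3$ in \cite{BM15}. We answer all three, and prove the conjectures for every $q$:

\medskip\noindent
{\bf Theorem 1:} Let $q$ be a prime power and $G=\PSL(2,q)$. Then every torsion unit in $V(\Z G)$ is rationally conjugate to an element of $G$.

\medskip\noindent
{\bf Theorem 2:} Let $q$ be a prime power and $G=\PSL(2,q)$. Then every finite subgroup of $V(\Z G)$ is rationally conjugate to a subgroup of $G$. In particular the strong Sylow theorem holds for all $q$.

\medskip\noindent
{\bf Theorem 3:} Let $q$ be a prime power. Then every finite subgroup of $V(\Z\SL(2,q))$ is rationally conjugate to a subgroup of $\SL(2,q)$.

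\medskip
To our knowledge, not even (ZC1) had been proved for a family of non-abelian simple groups known to be infinite. The new ingredient is cohomological. A finite subgroup $U$ of $V(\Z G)$ turns a modular group algebra $kG$ into a module for $G\times U$, and the cohomology of this module is just $H^*(U,k)$. This leaves little room for its variety, while non-zero partial augmentations produce points of that variety.

\section{Partial augmentations, varieties and known results}

Let $G$ be a finite group. The {\bf partial augmentation} $\eps_x(u)$ of an element $u$ of a group ring of $G$ is the sum of the coefficients of $u$ on the conjugacy class of $x$. Sums $\sum_x$ run over representatives of conjugacy classes. We write $\sim$ for rational conjugacy. It preserves partial augmentations, so on $G$ it is ordinary conjugacy.

\begin{lemma}\label{basic}
Let $u\in V(\Z G)$ have finite order $n$.
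\begin{enumerate}
\item[a)] If $n\neq1$, then $\eps_1(u)=0$ \cite[Prop.~1.4]{Sehgal}.
\item[b)] If $\eps_x(u)\neq0$, then $x^n=1$ \cite[Th.~2.3]{Her07}.
\item[c)] $n$ divides the exponent of $G$, and for a power $l$ of a prime $r$ one has $\sum_{x^l=1}\eps_x(u)\equiv\eps_1(u^l) \bmod r$ \cite[\S4]{CL}.
\item[d)] $u$ is rationally conjugate to an element of $G$ if and only if no power of $u$ has a negative partial augmentation \cite[Th.~2.5]{MRSW}.
\end{enumerate}
\end{lemma}

Parts a) and b) will often be used tacitly. For a finite subgroup $U$ of $V(\Z G)$ we call a homomorphism $\sigma:U\to G$ {\bf class-preserving} if $h\sim\sigma(h)$ for all $h\in U$. Such a map is injective and preserves character values, so \cite[Lemma~37.6]{Sehgal} gives:

\begin{lemma}\label{criterion}
If $\sigma:U\to G$ is class-preserving, then $U$ is rationally conjugate to $\sigma(U)$.
\end{lemma}

For a commutative ring $\OO$, the rule $(g,h)\cdot m=gmh^{-1}$ makes $\OO G$ a module for $G\times U$, the {\bf double action module}. Computing in the basis $G$ one sees that, for $g\in G$ and $c\in\OO G$,
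\begin{equation}\label{trace}
\text{the map } m\mapsto g^{-1}mc \text{ on } \OO G \text{ has trace } |C_G(g)|\,\eps_g(c).
\end{equation}

Let $k$ be an algebraically closed field of characteristic $r>0$ and $\Gamma$ a finite group. All $k\Gamma$-modules are finite-dimensional. We write $X^\Gamma$ for fixed points and $\widehat\Gamma$ for the sum of the elements of $\Gamma$. Let $H^\bullet(\Gamma)$ be $H^*(\Gamma,k)$ if $r=2$ and its even part otherwise, and let $\Var_\Gamma$ be its maximal ideal spectrum. Then $\Var_{\Gamma\times\Gamma'}=\Var_\Gamma\times\Var_{\Gamma'}$. For an elementary abelian $r$-group $E$ there is a natural identification $\Var_E=E\otimes_{\F_r}k$, so that $E\subseteq\Var_E$. Modulo nilpotent elements $H^\bullet(E)$ is then the ring $k[\Var_E]$ of polynomial functions, with the linear forms in degree 1 if $r=2$ and in degree 2 otherwise. The {\bf variety} $\Var_\Gamma(X)$ of a $k\Gamma$-module $X$ is the support of the $H^\bullet(\Gamma)$-module $\operatorname{Ext}^*_{k\Gamma}(X,X)$. It is closed and homogeneous. The following facts can be found in \cite[Vol.~II, Ch.~4 and 5]{Benson}; part e) is the theorem of J.~F.~Carlson \cite{Carlson}.

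\begin{lemma}\label{var}
Let $X$ and $Y$ be $k\Gamma$-modules.
\begin{enumerate}
\item[a)] $H^*(\Gamma,X)$ is finitely generated over $H^\bullet(\Gamma)$. If $\Gamma$ is an $r$-group, its support is $\Var_\Gamma(X)$.
\item[b)] $X$ is projective if and only if $\Var_\Gamma(X)\subseteq\{0\}$.
\item[c)] For $\Gamma'\leq\Gamma$, the preimages of $\{0\}$ and of $\Var_\Gamma(X)$ under $\Var_{\Gamma'}\to\Var_\Gamma$ are $\{0\}$ and $\Var_{\Gamma'}(X)$.
\item[d)] $\Var_\Gamma(X\otimes Y)\subseteq\Var_\Gamma(X)\cap\Var_\Gamma(Y)$.
\item[e)] If $\Var_\Gamma(X)\subseteq\Var_0\cup\Var_1$ for closed homogeneous sets with $\Var_0\cap\Var_1=\{0\}$, then $X=X_0\oplus X_1$ with $\Var_\Gamma(X_i)\subseteq\Var_i$.
\end{enumerate}
\end{lemma}

Elements of $H^\bullet(\Gamma)$ are evaluated at points of $\Var_{\Gamma'}$ by restriction. If a $k[G\times U]$-module $X$ is projective over $kG$, the Lyndon--Hochschild--Serre spectral sequence gives an isomorphism of $H^*(U,k)$-modules
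\begin{equation}\label{LHS}
H^*(G\times U,X)\cong H^*(U,X^G).
\end{equation}

From now on $G=\PSL(2,q)$ with $q=p^f$. Its subgroups were determined by Dickson, and we refer to \cite[II.8]{Huppert} for the following. Put $e=(q-1)/\gcd(2,q-1)$. We identify the upper unitriangular Sylow $p$-subgroup $P$ with $(\F_q,+)$. We identify the diagonal subgroup $T$ with the group of $e$-th roots of unity in $\F_q$, acting on $P$ by multiplication. Then $B=PT$ is the normalizer of $P$. Every $0\neq y\in P$ has centralizer $P$, and its conjugates in $P$ form the orbit $Ty$. Every element of $G$ which is not of order $p$ lies in a cyclic subgroup of order $(q\pm1)/\gcd(2,q-1)$, called a torus. A torus has index 2 in a dihedral subgroup. For an element $x$ of order greater than 2 in the torus, these two groups are $C_G(x)$ and $N_G(\langle x\rangle)$. All involutions of $G$ are conjugate.

If $p$ is odd, then $G$ contains $A_4$, it contains $S_4$ if it has an element of order 4, and it contains $A_5$ if $5$ divides $|G|$. Moreover a subgroup whose Sylow $p$-subgroups have order $q_0$ and are not normal is then isomorphic to $\PSL(2,q_0)$ or $\PGL(2,q_0)$, or to $A_5$ with $q_0=3$.

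Let $\Theta_l$ be the representation of $G$ on the binary forms of degree $2l$ over $\F_q$, and $\varphi_l$ its Brauer character. As usual we identify the roots of unity of order prime to $p$ in characteristic $p$ and in characteristic $0$.

\begin{lemma}\label{Theta}
\begin{enumerate}
\item[a)] For every $p$-regular $x\in G$ there is a root of unity $\alpha_x$, unique up to inversion, such that for all $l$ the eigenvalues of $\Theta_l(x)$ are the $\alpha_x^i$ with $|i|\leq l$ \cite[Lemma~1.2]{Mar16}. It has the same order as $x$ and determines the class of $x$.
\item[b)] If $u\in V(\Z G)$ has finite order prime to $p$ and $\Theta$ is a $p$-modular representation of $G$ with Brauer character $\varphi$, then the sum $\varphi(u)$ of the lifted eigenvalues of $\Theta(u)$ is $\sum_x\eps_x(u)\varphi(x)$, with $x$ running over the $p$-regular classes \cite[\S3]{Her07}.
\end{enumerate}
\end{lemma}

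Here $\alpha_x$ is the quotient of the eigenvalues of a preimage of $x$ in $\SL(2,q)$. Part b) holds for every finite group. It shows that rationally conjugate $p$-regular units have the same eigenvalues under $\Theta$.

\section{Proof of the results}

We begin with two propositions in which $r$ is either $p$ or an odd prime divisor of $|G|$, and $k$ is an algebraic closure of $\F_r$. Let $R$ be a Sylow $r$-subgroup of $G$, with $R=P$ if $r=p$. Put $N=N_G(R)$, $C=C_G(R)=R\times K$ and $W=N/C$. The group $C$ is abelian, and it is the centralizer of each of its elements of order divisible by $r$. Hence $N\cap N^g$ is an $r'$-group for $g\notin N$.

The $r'$-group $W$ acts freely on $\Var_R\setminus\{0\}$. Indeed, for $r\neq p$ it has order 2 and acts as $-1$ on the line $\Var_R$. For $r=p$ we have $K=1$ and $W=T$. The linear forms $x_i$ on $\Var_P$ extending $y\mapsto y^{p^i}$, for $i\in\Z/f\Z$, are coordinates on $\Var_P$, and $x_i(ta)=t^{p^i}x_i(a)$ for $t\in T$ and $a\in\Var_P$.

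The first proposition is in the spirit of the work of D.~J.~Benson, Carlson and G.~R.~Robinson on modules without cohomology \cite{BCR}.

\begin{prop}\label{support}
Let $Q$ be a finite $r$-group, $X$ a $k[G\times Q]$-module and $(a,b)\in\Var_{R\times Q}(X^K)$ with $a\neq0$. If $\gamma\in H^\bullet(G\times Q)$ annihilates $H^*(G\times Q,X)$, then $\gamma(a,b)=0$.
\end{prop}

\noindent{\it Proof:}
Put $Y=H^*(C\times Q,X)=H^*(R\times Q,X^K)$ and let $\mathfrak m$ be the maximal ideal of $H^\bullet(R\times Q)$ belonging to $(a,b)$. By Lemma~\ref{var}~a) and Nakayama's Lemma, $Y\neq\mathfrak mY$. The ideals $w\mathfrak m$, $w\in W$, are distinct. So by the Chinese Remainder Theorem some element of $Y\setminus\mathfrak mY$ lies in $(w\mathfrak m)Y$ for all $w\neq1$. The sum of its images under $W$ is an element $\theta$ of $Y^W=H^*(N\times Q,X)$ with $\theta\notin\mathfrak mY$.

By Lemma~\ref{var}~c) there is a homogeneous $\eta\in H^\bullet(G)$ of positive degree with $\eta(a)\neq0$. For $g\notin N$ it restricts to zero on $(N\cap N^g)\times Q$. By the Mackey formula, $\eta\theta$ is therefore the restriction of its own transfer to $G\times Q$. Hence $\gamma\eta\theta=0$, and reading this in $Y/\mathfrak mY$ gives $\gamma(a,b)=0$. \qed

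\begin{prop}\label{section}
Let $u\in V(\Z G)$ be a torsion unit with $r$-part $v\neq1$, and let $y\in R$ have the same order as $v$. Then
$$\sum_{\kappa\in K}\eps_{y\kappa}(u)=\eps_y(v).$$
\end{prop}

Note that the elements $y\kappa$ represent, without repetition, the classes of $G$ whose $r$-part is conjugate to $y$.

\medskip\noindent{\it Proof:}
Let $\OO$ be the ring of Witt vectors over $k$. Write $u=vw$ and $Q=\langle v\rangle$. There are orthogonal idempotents $\pi_\xi\in\OO\langle w\rangle$, indexed by roots of unity, with $1=\sum\pi_\xi$ and $w=\sum\xi\pi_\xi$. Fix $\xi\neq1$ and consider the summand $L=\OO G\pi_\xi$ of the double action module for $G\times Q$. Its reduction $X=k\otimes L$ is projective over $kG$, and $X^G=0$ since $\pi_\xi$ has augmentation $0$. So $H^*(G\times Q,X)=0$ by \eqref{LHS}, and Proposition~\ref{support} with $\gamma=1$ shows that $\Var_{R\times Q}(X^K)\subseteq\{0\}\times\Var_Q$.

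The group $\langle(y,v)\rangle$ projects injectively into $R$. By Lemma~\ref{var}~b) and c), $X^K$ is free over this group, and hence so is $L^K$. Thus $(y,v)^{-1}$ has trace $0$ on $L^K$. By \eqref{trace} this means
$$0=\frac1{|K|}\sum_{\kappa\in K}|C|\,\eps_{y\kappa}(v\pi_\xi).$$
As $u-v=\sum_{\xi\neq1}(\xi-1)v\pi_\xi$, we obtain $\sum_\kappa\eps_{y\kappa}(u)=\sum_\kappa\eps_{y\kappa}(v)=\eps_y(v)$. \qed

\medskip
For the rest of the paper $k$ is an algebraic closure of $\F_q$, and $M=kG$ is the double action module for the group of units under consideration.

\begin{prop}\label{pgroups}
Let $Q\neq1$ be a finite $p$-subgroup of $V(\Z G)$. Then $Q$ is elementary abelian and there is a class-preserving homomorphism $\iota:Q\to P$ with the following properties.
\begin{enumerate}
\item[a)] There is a homomorphism $\tau$ from the normalizer of $Q$ in $V(\Z G)$ to $T$ such that $\iota(hzh^{-1})=\tau(h)\iota(z)$ in $\F_q$ for all $z\in Q$.
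\item[b)] Extend $\iota$ linearly to $\Var_Q$ and put $L_t=\{(t\iota(b),b)\mid b\in\Var_Q\}$ for $t\in T$. Then $\Var_{P\times Q}(M)$ is contained in $(\{0\}\times\Var_Q)\cup\bigcup_{t\in T}L_t$, but not in $\{0\}\times\Var_Q$.
\end{enumerate}
\end{prop}

\noindent{\it Proof:}
By Lemma~\ref{basic}~c), $Q$ has exponent $p$. Assume first that $Q$ is abelian, of order $p^s$. By \eqref{LHS}, $H^*(G\times Q,M)$ is a free $H^*(Q,k)$-module on the generator $\widehat G$ of degree $0$. So the equation $\eta\cdot\widehat G=\rho(\eta)\cdot\widehat G$ defines a homomorphism of graded algebras $\rho:H^\bullet(G)\to H^\bullet(Q)$, and $\eta-\rho(\eta)$ annihilates $H^*(G\times Q,M)$. A unit of $V(\Z G)$ normalizing $Q$ acts compatibly on $H^*(G\times Q,k)$ and $H^*(G\times Q,M)$. It fixes $\eta$ and $\widehat G$, hence also $\rho(\eta)$.

Since $P$ is an abelian Sylow subgroup, $H^\bullet(G)=H^\bullet(P)^T$. Factoring out nilpotent elements we regard $\rho$ as a degree-preserving homomorphism $k[\Var_P]^T\to k[\Var_Q]$. Proposition~\ref{support} gives
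\begin{equation}\label{graph}
\eta(a)=\rho(\eta)(b)\qquad\text{for }\eta\in k[\Var_P]^T\text{ and }(a,b)\in\Var_{P\times Q}(M),\ a\neq0.
\end{equation}

Let $1\neq z\in Q$ and choose $0\neq y_z\in P$ with $\eps_{y_z}(z)\neq0$. By \eqref{trace} the element $(y_z,z)^{-1}$ has non-zero trace on $\Z G$. So $M$ is not free over $\langle(y_z,z)\rangle$, and $(y_z,z)\in\Var_{P\times Q}(M)$. Now \eqref{graph} with $\eta=x_0^e$ shows that $y_z^e$, and thus the class of $y_z$, is determined by $z$. So every element of $Q$ has only one non-zero partial augmentation, and $z\sim y_z$ by Lemma~\ref{basic}~d).

Next we show that the $y_z$ can be chosen to depend linearly on $z$. For $i\in\Z/f\Z$ put
$$\Lambda_i=\rho(x_i^e),\qquad \Psi_i=\rho(x_i^px_{i+1}^{e-1})/\Lambda_{i+1}.$$
For $1\neq z\in Q$, equation \eqref{graph} gives $\Lambda_i(z)\neq0$ and $\Psi_i(z)=1$. The rational function $\Psi_i$ is homogeneous of degree $p-1$ and satisfies $\Psi_i^e=\Lambda_i^p/\Lambda_{i+1}$.

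We claim that every $\Lambda_{i+1}$ is the $e$-th power of a linear form. This is clear for $s=1$. Let $s\geq2$. A polynomial of degree less than $s(p-1)$ has sum $0$ over $Q\cong\F_p^s$. If $\Psi_i$ were a polynomial, its sum over $Q$ would be $|Q|-1\neq0$. So some irreducible polynomial divides the reduced denominator of $\Psi_i$, and its $e$-th power divides $\Lambda_{i+1}$. As $\Lambda_{i+1}$ is a form of degree $e$, the claim follows.

Choose a linear form $\ell_0$ with $\ell_0^e=\Lambda_0$. Then $\ell_0(z)^e=y_z^e$, that is $\ell_0(z)\in Ty_z$, for $1\neq z\in Q$. So $\iota=\ell_0|_Q$ is a class-preserving homomorphism $Q\to P$. A unit $h$ normalizing $Q$ fixes $\ell_0^e$ and so multiplies $\ell_0$ by some $\tau(h)\in T$. This proves a).

For $0\leq i\leq f-2$ put $\ell_{i+1}=\ell_i^p/\Psi_i$. Inductively $\ell_{i+1}^e=\Lambda_{i+1}$, so $\ell_{i+1}$ is a linear form by the claim, and $\ell_{i+1}(z)=\ell_i(z)^p$ on $Q$. Hence $\ell_i=x_i\circ\iota$. Both $\rho$ and $\eta\mapsto\eta\circ\iota$ send $T$-invariant monomials to non-zero polynomials, so they extend multiplicatively to the group of $T$-invariant Laurent monomials. This group is generated by $x_0^e$ and the $x_i^p/x_{i+1}$ with $0\leq i\leq f-2$, on which the two maps agree. Thus $\rho(\eta)=\eta\circ\iota$ for all $\eta$. As invariants separate $T$-orbits, \eqref{graph} gives the inclusion in b). The points $(y_z,z)$ give the other assertion of b).

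Finally let $Q$ be arbitrary. A maximal abelian normal subgroup $Q_0$ of $Q$ is its own centralizer in $Q$. Apply a) to $Q_0$. As $T$ is a $p'$-group, $\tau(Q)=1$. So $Q$ centralizes $Q_0$ and $Q=Q_0$. \qed

\bigskip\noindent{\it Proof of Theorem 1:}
Units of order $p$ are covered by Proposition~\ref{pgroups}, and there are none of order $p^2$. Suppose $u$ has order $pr$ for a prime $r\neq p$, and let $v$ be its $p$-part. By Proposition~\ref{section}, $\eps_y(u)=\eps_y(v)$ for all $y$ of order $p$. Hence $\sum_{x^p=1}\eps_x(u)=1$. Since $\eps_1(u^p)=0$, this contradicts Lemma~\ref{basic}~c).

It remains to consider a unit $u$ of order $n$ prime to $p$. As there is only one class of involutions we may take $n\geq3$. By induction, $u^i$ is rationally conjugate to a group element whenever $\gcd(i,n)>1$. So it suffices to show that $u$ has no negative partial augmentation. Let $\mu_l$ be the group of $l$-th roots of unity, $\Phi_l$ the $l$-th cyclotomic polynomial and $\Tr=\Tr_{\Q(\mu_n)/\Q}$. Sums $\sum_x$ now run over the classes with $x^n=1$. Put
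$$\psi_i=\sum_x\eps_x(u)(\alpha_x^i+\alpha_x^{-i}).$$
Then $\varphi_l(u)=1+\psi_1+\dots+\psi_l$ and $\sum_{i \bmod n}\psi_i=2n\,\eps_1(u)=0$.

\medskip\noindent
{\bf Step 1:} {\it $\Theta_1(u)$ has eigenvalues $1,\zeta,\zeta^{-1}$ with $\zeta$ of order $n$. If $n$ is a power of $2$, then moreover $\Tr(\psi_i)=0$ for $0<i<n/2$, and $\psi_{n/2}=-2$.}

Since $\varphi_1$ is real-valued on $\langle u\rangle$, the eigenvalues are $\delta,\zeta,\zeta^{-1}$ with $\zeta\in\mu_n$ and $\delta=\det\Theta_1(u)=\pm1$. If an odd prime $t$ divides $n$, then $\delta=\det\Theta_1(u^t)=1$ by induction.

Let $n$ be a power of 2 and put $\lambda=\frac2n\Tr$. This map fixes $\pm1$ and kills the other elements of $\mu_n$. For $l<n/2$ the eigenvalue 1 of $\Theta_l(u^2)$ is simple. So exactly one eigenvalue of $\Theta_l(u)$ is $\pm1$, and it equals $\lambda(\varphi_l(u))$. By Lemma~\ref{basic}~c) the number $s_i=\sum_{x^i=1}\eps_x(u)$ is even for $0<i<n$. Hence $\lambda(\psi_i)=4s_i-2s_{2i}$ is divisible by 4 for $0<i<n/2$. It follows that $\lambda(\varphi_l(u))=1$ for all $l<n/2$. This gives $\delta=1$ and $\lambda(\psi_i)=0$ for $0<i<n/2$. Applying $\lambda$ to $\sum_i\psi_i=0$ we get $\psi_{n/2}=-\psi_0=-2$.

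Finally, if $z\in\langle u\rangle$ has prime order $r$, then $\Tr_{\Q(\mu_r)/\Q}(\varphi_1(z))=r-3$, so $\Theta_1(z)\neq1$. Thus $\zeta$ has order $n$ in both cases.

\medskip\noindent
{\bf Step 2:} {\it A Laurent polynomial.}
Write $\alpha_x=\zeta^{j_x}$ and put
$$F(X)=\sum_x\eps_x(u)(X^{j_x}+X^{-j_x})-X-X^{-1}\in\Z[X,X^{-1}].$$
Then $F(1)=F(\zeta)=0$ and $\sum_{\xi\in\mu_n}F(\xi)=0$. We also have:
\begin{itemize}
\item[$(*)$] If $n$ is even, $t$ is an odd prime and $t^a>1$ is the $t$-part of $n$, then $F$ is congruent modulo $X^{t^a}-1$ to an element of $\Z[X^t]$.
\end{itemize}
Indeed, the $t$-part of $u$ is rationally conjugate to some $y\in G$, and we may take $\alpha_y$ to be the $t$-part of $\zeta$. Let $t\nmid j$. The $t$-part of $x$ is conjugate to $y^j$ if and only if $j_x\equiv\pm j \bmod t^a$. By Proposition~\ref{section} the sum of the $\eps_x(u)$ over these $x$ is $1$ if $j\equiv\pm1 \bmod t^a$, and $0$ otherwise. So $X^j$ has coefficient $0$ in $F$ modulo $X^{t^a}-1$.

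If $F$ vanishes on $\mu_n$, then $F\equiv0$ modulo $X^n-1$. Since $\pm j_x \bmod n$ determines the class of $x$, all $\eps_x(u)$ are then $0$ or $1$ and we are done. Assume otherwise. Following \cite{MRS}, let $d\geq1$ be minimal with $F(\zeta^d)\neq0$. By Galois conjugation $d$ divides $n$, and $1<d<n$. Put
$$m=n/d,\qquad\omega=\zeta^d,\qquad D=F(\omega)\neq0.$$
If $m$ is the smallest prime divisor of $n$, then $F$ vanishes at all elements of $\mu_n$ not of order $m$, and so $\Tr(D)=0$. In particular $m\neq2$.

If $r$ is a prime and $r^j>1$ divides $d$, then $F$ vanishes at $\zeta^{d/r^j}$, so $\Phi_{mr^j}$ divides $F$. Modulo $r$ this polynomial is a power of $\Phi_m$, so $r$ divides $\Phi_{mr^j}(\omega)$. Taking the product over all such $r^j$ we recover an observation from \cite{MRS}:
\begin{equation}\label{div}
d\text{ divides }D\text{ in }\Z[\omega].
\end{equation}

\noindent
{\bf Step 3:} {\it The eigenvalues of $\Theta_d(u)$.}
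As $m\geq3$, the set $I=\{\zeta^j\mid |j|\leq d\}$ has $2d+1$ elements. For $\xi\in\mu_n$ let $\Delta(\xi)$ be the multiplicity of $\xi$ as an eigenvalue of $\Theta_d(u)$, diminished by 1 if $\xi\in I$. Then
$$\sum_{\xi\in\mu_n}\Delta(\xi)\xi^i=\varphi_d(u^i)-\sum_{|j|\leq d}\zeta^{ij}.$$
For $\gcd(i,n)>1$ this is $0$, by induction and Step~1. For $i=1$ it is $F(\zeta)+\dots+F(\zeta^d)=D$. Fourier inversion, which is the HeLP-method in this situation, gives
$$D=\sum_{\xi\in\mu_n}\Delta(\xi)\xi,\qquad\Delta(\xi)=\frac1n\Tr(D\xi^{-1}).$$
So $\Delta$ is a non-zero integer-valued function with the following properties.
\begin{enumerate}
\item[(i)] $\Delta(\xi)=\Delta(\xi^{-1})\geq-1$, and $\Delta$ is negative only on $I$.
\item[(ii)] For each prime $r$ dividing $n$, the sum of $\Delta$ over any coset of $\mu_r$ is $0$.
\end{enumerate}
If $n$ has an odd prime divisor $t$, summing over $\mu_t$ shows that $\Delta(1)$ is even. If $n$ is even, then $\Delta(-\xi)=-\Delta(\xi)$, so $|\Delta|\leq1$. If $n$ is a power of 2, then $\Tr(D)=0$ by Step~1. Together:
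\begin{enumerate}
\item[(iii)] $\Delta(1)\geq0$, and $\Delta(1)=0$ if $n$ is even.
\end{enumerate}

Write $n=n_1n_2$, where $n_2$ is the largest divisor of $n$ prime to $m$. For $\xi_i\in\mu_{n_i}$ we have
$$n\Delta(\xi_1\xi_2)=\Tr_{\Q(\mu_{n_1})/\Q}(D\xi_1^{-1})\cdot\Tr_{\Q(\mu_{n_2})/\Q}(\xi_2^{-1}).$$
The trace of $\xi_1$ from $\Q(\mu_{n_1})$ to $\Q(\mu_m)$ is $\sum_{j \bmod n_1/m}\xi_1^{1+jm}$. As $D\in\Q(\mu_m)$, the first factor therefore vanishes unless $\xi_1\in\mu_m$. So $\Delta$ is not zero on $\mu_m$, and by (ii) there is $\xi_1\in\mu_m$ with $\Delta(\xi_1)=-1$. If $\xi_2\in\mu_{n_2}$ has prime order $r$, then $\Delta(\xi_1\xi_2)=1/(r-1)$, which forces $r=2$. So $n_2$ is a power of 2, and the second factor vanishes unless $\xi_2=\pm1$. We have shown:
\begin{enumerate}
\item[(iv)] Every odd prime divisor of $n$ divides $m$. If $n$ is even and $m$ is odd, $\Delta$ is supported on $\mu_{2m}$. Otherwise it is supported on $\mu_m$.
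\end{enumerate}

\noindent
{\bf Step 4:} {\it The contradiction.}
For a prime $r$ let $v_r$ be an extension of the $r$-adic valuation to $\Q(\mu_n)$, with $v_r(r)=1$. For $1\neq\xi\in\mu_n$, the value $v_r(1-\xi)$ is $1/(r^{j-1}(r-1))$ if $\xi$ has order $r^j$, and $0$ if its order is not a power of $r$. Note that $I\cap\mu_m=\{1,\omega,\omega^{-1}\}$.

\smallskip
{\it a) $n$ is odd.} By (i)--(iv), $\Delta$ is negative exactly at $\omega^{\pm1}$, and for some $\xi\in\mu_m$
$$D=\xi+\xi^{-1}-\omega-\omega^{-1}=\xi^{-1}(1-\xi\omega)(1-\xi\omega^{-1}).$$
By \eqref{div}, $v_r(D)\geq1$ for some odd prime $r$. So both $\xi\omega$ and $\xi\omega^{-1}$ have order 3. Hence $m=3$, $\xi=1$ and $D=3$. But now $m$ is the smallest prime divisor of $n$, so $\Tr(D)=0$, a contradiction.

\smallskip
{\it b) $m$ is even.} Here $\Delta$ is $-1$ at $\omega^{\pm1}$, it is $1$ at $-\omega^{\pm1}$ and $0$ elsewhere. So
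$$D=-2\omega^{-1}(1+\omega^2),$$
and $m\neq4$. Suppose that $n$ is a power of 2. Then $F(1)=F(-1)=0$ by Step~1, and these are multiple zeros because $F(X)=F(X^{-1})$. So $(X^2-1)^2\Phi_n$ divides $F$, and $2(1-\omega^2)^2$ divides $D$. This is impossible, since $m\geq8$ gives $v_2(1+\omega^2)=v_2(1-\omega^2)>0$.

So an odd prime $t$ divides $n$. By (ii) the coset $\omega\mu_t$ contains $-\omega^{-1}$. Hence $-\omega^2$ has order $t$ and $m=4t$. Now $v_2(D)=1$ and $v_r(D)<1$ for odd $r$, so $d=2$ and $n=8t$ by \eqref{div}. By $(*)$, $F$ is constant on $\mu_t$, hence zero there. Thus $\Phi_{8t}(\omega)\Phi_t(\omega)$ divides $D$. The first factor is divisible by 2. The second is divisible by $\omega-\omega_t$, where $\omega_t$ is the $t$-part of $\omega$, and $v_2(\omega-\omega_t)=\frac12$. This contradicts $v_2(D)=1$.

\smallskip
{\it c) $n$ is even and $m$ is odd.} The element $\nu=-\zeta^{d/2}$ has order $m$, and $I\cap\mu_{2m}=\{1,-\nu^{\pm1},\nu^{\pm2}\}$. On $\mu_m$, therefore, $\Delta$ can be negative only at $\nu^{\pm2}$ and positive only at $\nu^{\pm1}$. By (ii) both signs occur. So $m\neq3$ and
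$$D=2(\nu+\nu^{-1}-\nu^2-\nu^{-2})=-2\nu^{-2}(1-\nu)(1-\nu^3).$$
For every prime $t$ dividing $m$ the coset $\nu\mu_t$ contains $\nu^2$ or $\nu^{-2}$, so $m$ divides $3t$. Hence either $m=t\geq5$, or $m=9$ and $t=3$. Accordingly $v_t(D)$ is $2/(t-1)$ or $2/3$, so $0<v_t(D)<1$. By \eqref{div}, $t\nmid d$, so $m$ is the $t$-part of $n$. Now $(*)$ gives $D\in\Z[\omega^t]$. Since $D$ is real and $\omega^t$ has order 1 or 3, we get $D\in\Z$. This contradicts $0<v_t(D)<1$, and Theorem~1 is proved. \qed

\bigskip
By Theorem 1 and Lemma~\ref{Theta}, a $p$-regular torsion unit $h$ and a $p$-regular $g\in G$ are rationally conjugate if and only if $\varphi_1(h)=\varphi_1(g)$.

\medskip\noindent
{\bf Notation:} In the next two statements $U$ is a finite subgroup of $V(\Z G)$ with a Sylow $p$-subgroup $Q\neq1$, and $\iota$ and $\tau$ are as in Proposition~\ref{pgroups}. For $1\neq z\in Q$, Theorem~1 shows that $C_U(z)$ is a $p$-group, so $C_U(z)=Q$. Hence distinct Sylow $p$-subgroups of $U$ intersect trivially, and either $Q$ is normal or $O_p(U)=1$. Moreover $N_U(Q)=Q\rtimes A$, where $A$ acts freely on $Q\setminus\{1\}$ and is embedded in $T$ by $\tau$.

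\begin{prop}\label{normal}
If $Q$ is normal in $U$, then the homomorphism $U\to B$ which is $\iota$ on $Q$ and $\tau$ on $A$ is class-preserving.
\end{prop}

\noindent{\it Proof:}
Every element of $U\setminus Q$ is conjugate in $U$ to some $c\in A$, so we have to show $\varphi_1(c)=\varphi_1(\tau(c))$. If $|Q|\leq3$, then $|A|\leq2$ and this is clear. Let $|Q|>3$.

The group $E=P\times Q$ is a Sylow $p$-subgroup of $G\times U$, and $\Var_{G\times U}$ is the quotient of $\Var_E$ by $T\times A$. The subspaces $\{0\}\times\Var_Q$ and $L_t$, $t\in T$, of $\Var_E$ meet pairwise in $\{0\}$. The group $T\times A$ fixes the first one and permutes the others, with $(t,c)L_1=L_{t\tau(c)^{-1}}$. By Proposition~\ref{pgroups}~b) and Lemma~\ref{var}~c), e) there is a decomposition $M=M_0\oplus M_1$ of $k[G\times U]$-modules with
$$\Var_E(M_0)\subseteq\{0\}\times\Var_Q,\qquad\Var_E(M_1)\subseteq\bigcup_{t\in T}L_t,$$
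and $M_1$ is not projective.

Let $S$ be a $kG$-module, with $U$ acting trivially. We have $\Ind_B^Gk=k\oplus\mathrm{St}$, where the Steinberg module $\mathrm{St}$ is projective over $kG$. So $\Var_E(\mathrm{St})\subseteq\{0\}\times\Var_Q$, and $M_1\otimes S\otimes\mathrm{St}$ is a projective $k[G\times U]$-module by Lemma~\ref{var}~b), d). Its $G$-fixed points form a projective $kU$-module. Hence, as $kU$-modules,
\begin{equation}\label{GB}
(M_1\otimes S)^B\cong(M_1\otimes S)^G\oplus(\text{projective}).
\end{equation}

Now restrict $M_1$ to $B\times U$, in which $E$ is normal. A non-projective indecomposable summand $M'$ is a summand of $\Ind_E^{B\times U}Y$ for some non-projective indecomposable summand $Y$ of $M'|_E$. By Lemma~\ref{var}~e), $\Var_E(Y)$ lies in a single $L_t$, and after conjugating $Y$ it lies in $L_1$. As $\Var_E(Y)\neq\{0\}$, the inertia group of $Y$ is contained in the stabilizer
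$$\Sigma=E\cdot\{(\tau(c),c)\mid c\in A\}$$
of $L_1$. By Clifford theory \cite[Vol.~I, \S3.13]{Benson}, every indecomposable summand of $\Ind_E^{B\times U}Y$ is induced from this inertia group and restricts to $E$ as a sum of conjugates of $Y$. Collecting the summands $M'$ we obtain
$$M_1|_{B\times U}\cong\Ind_\Sigma^{B\times U}Z\oplus(\text{projective}),$$
where $Z\neq0$ and $Z|_E$ has no free summand, i.e.\ $\widehat EZ=0$. Being a summand of $M|_\Sigma$, the module $Z$ is free over $kP$. We have $B\Sigma=B\times U$ and $B\cap\Sigma=P$. So the $B$-fixed points of $(\Ind_\Sigma^{B\times U}Z)\otimes S$ are isomorphic to $(Z\otimes S)^P$ as a module for $\Sigma/P\cong U$, where $c\in A$ acts as $(\tau(c),c)$. With \eqref{GB} this gives
\begin{equation}\label{stable}
(Z\otimes S)^P\oplus(\text{projective})\cong(M_1\otimes S)^G\oplus(\text{projective}).
\end{equation}

First take $S=k$. The module $Z^P=\widehat PZ$ is non-zero and annihilated by $\widehat Q$, so it has no non-zero projective summand. Since $M_1^G\subseteq k\widehat G$, the Krull--Schmidt Theorem shows that $Z^P$ is the trivial $kU$-module.

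Now let $S$ afford $\Theta_1$. As a $kB$-module it has three one-dimensional composition factors, on which $P$ acts trivially. The functor $(Z\otimes-)^P$ is exact, because $Z$ is free over $kP$. So $(Z\otimes S)^P$ has dimension 3, and $c$ acts on it with the eigenvalues of $\Theta_1(\tau(c))$. As $|Q|>3$, this module has no non-zero projective summand. By \eqref{stable} it is isomorphic to a summand of
$$(M\otimes S)^G=\Big\{\sum_{g\in G}g\otimes gs\ \Big|\ s\in S\Big\},$$
and by dimension to all of it. Here $c$ acts on the parameter $s$ as $\Theta_1((c^{-1})^*)$, where $*$ is the linear extension of $g\mapsto g^{-1}$. The map $h\mapsto(h^{-1})^*$ is an automorphism of the unit group of $\Q G$ which fixes $G$ elementwise. So $(c^{-1})^*\sim c$ by Theorem~1, and $\varphi_1(c)=\varphi_1(\tau(c))$. \qed

\begin{lemma}\label{adjust}
Let $p$ be odd, let $Q$ not be normal in $U$ and let $\sigma:U\to G$ be an injective homomorphism. After conjugating $\sigma$ by a suitable element of $\PGL(2,q)$, we have $z\sim\sigma(z)$ for all $z\in U$ of order $p$.
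\end{lemma}

\noindent{\it Proof:}
By Dickson's list $|A|\geq(|Q|-1)/2$. So $A$ has at most two orbits on $Q\setminus\{1\}$, and each of them is too large to lie in a proper subgroup of $Q$. Fix $1\neq z\in Q$. After conjugation we have $\sigma(z)=\iota(z)$, and then $\sigma(Q)\leq P$ and $\sigma(A)\leq B$. The image of $\sigma(A)$ in the cyclic group $B/P=T$ has order $|A|$, so it is $T_0=\tau(A)$. Thus both $\sigma$ and $\iota$ map $A$-orbits onto $T_0$-orbits, and they map the orbit of $z$ onto the same set. As this orbit generates $Q$, we get $\sigma(Q)=\iota(Q)$. So the second orbit, if there is one, also has the same image under both maps. Hence $\sigma(z')\in T_0\iota(z')$ for all $z'\in Q$, and the lemma follows from Sylow's Theorem. \qed

\medskip
Note that conjugation by $\PGL(2,q)$ fixes every $p$-regular class of $G$.

\bigskip\noindent{\it Proof of Theorem 2:}
Let $U$ be a finite subgroup of $V(\Z G)$. By Lemma~\ref{criterion} we need a class-preserving homomorphism $U\to G$, and by Proposition~\ref{normal} we may assume $O_p(U)=1$. By Theorem~1 every element of $U$ is $p$-regular or of order $p$.

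If $\Theta$ is a faithful representation of $G$ over $\F_q$ of determinant 1, let $\Theta^U$ be the direct sum of the composition factors of its restriction to $U$. For a $p$-regular $h\in U$ with $h\sim g\in G$, the matrices $\Theta^U(h)$ and $\Theta(g)$ have the same eigenvalues. So $\Theta^U$ has determinant 1, and its kernel is a normal $p$-subgroup and hence trivial.

\smallskip
{\it a) $p=2$.} Let $\Theta$ be the natural representation of $G=\SL(2,q)$. Then $\Theta^U$ is an embedding $U\to G$. It is class-preserving, because the classes of elements of odd order are determined by eigenvalues and all involutions are conjugate.

\smallskip
{\it b) $p$ is odd and divides $|U|$.} Over $k$ the representation $\Theta_1^U$ is semisimple with real Brauer character, so it is self-dual. We claim that it is irreducible. It is not diagonalizable, as $p$ divides $|U|$. If it had an irreducible constituent of degree 2, this would be self-dual, and faithful because $\det\Theta_1^U=1$. So $U$ would embed in $\mathrm O(2,k)$ or in $\SL(2,k)$. The first group has no element of order $p$. In the second case, $U$ has even order since it has a non-trivial real irreducible Brauer character. So $U$ contains the central involution of $\SL(2,k)$ and thus an element of order $2p$, which is impossible.

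Being absolutely irreducible, self-dual and of odd degree, $\Theta_1^U$ preserves a non-degenerate symmetric bilinear form over $\F_q$. This gives an embedding $\sigma:U\to\mathrm{SO}(3,q)\cong\PGL(2,q)$, where the isomorphism is the adjoint representation of $\PGL(2,q)$, which extends $\Theta_1$. A $p$-regular element of order greater than 2 in $\PGL(2,q)$ is determined up to conjugacy by its eigenvalues in this representation. So $\sigma(h)\in G$ for all $p$-regular $h$ of order greater than 2, and of course also for $h$ of order $p$.

If $\sigma^{-1}(G)$ had index 2 in $U$, all elements outside of it would therefore be involutions. It would then be abelian, contradicting $O_p(U)=1$. Hence $\sigma(U)\leq G$, and $h\sim\sigma(h)$ for all $p$-regular $h$. Lemma~\ref{adjust} completes this case.

\smallskip
{\it c) $p$ is odd and does not divide $|U|$.} Now $\varphi_1|_U$ is a faithful real-valued ordinary character of degree 3 and determinant 1. We show that it is afforded by a real representation, extending the argument used in \cite{HHK} for the quaternion group. Otherwise $\varphi_1|_U=1+\chi$ with $\chi$ irreducible of Frobenius--Schur indicator $-1$, and $U$ is a non-abelian subgroup of $\mathrm{SU}(2)$. So $U$ has a central involution and an element of order 4. Let $q\equiv\delta \bmod 4$ with $\delta=\pm1$. Every element of $U$ is a power of an element of even order, and hence rationally conjugate into a torus of order $(q-\delta)/2\geq4$.

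The group $G$ has an irreducible character $\psi$ of degree $q+\delta$ with $\psi(x)=\delta(\alpha_x+\alpha_x^{-1})$ for all $x\neq1$ in this torus, and $\psi$ is afforded by a real representation; see \cite{Janusz} or \cite[\S2]{HHK}. The generalized character $\psi|_U-\delta\chi$ vanishes outside the identity, so it is $l$ times the regular character for some $l\in\Z$. Thus $\chi$ occurs in $\psi|_U$ with the odd multiplicity $\delta+2l$. This is impossible for a character of indicator $-1$ in a real representation.

So $U$ embeds in $\mathrm{SO}(3,\mathbb R)$, and $U$ is cyclic, dihedral, $A_4$, $S_4$ or $A_5$. The cyclic case is Theorem~1. If $U$ is dihedral (possibly of order 4) with cyclic subgroup $\langle h\rangle$ of index 2, choose $g\in G$ with $h\sim g$. Then $g$ is inverted by an involution outside $\langle g\rangle$, so $h\mapsto g$ extends to an embedding of $U$, which is class-preserving.

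In the three remaining cases Theorem~1 and Dickson's list provide an embedding $\sigma:U\to G$. By Lemma~\ref{Theta}~a), $G$ has at most one $p$-regular class of elements of each of the orders 2, 3 and 4. If $U\cong A_5$, then both $U$ and $G$ have two classes of elements of order 5, interchanged by squaring. So $\sigma$ is class-preserving, possibly after composing it with an outer automorphism of $A_5$. \qed

\bigskip\noindent{\it Proof of Theorem 3:}
For even $q$ this is Theorem~2. Let $q$ be odd, let $\tilde G=\SL(2,q)$ with central involution $J$, and let a bar denote the natural map $\Z\tilde G\to\Z G$. We use three facts from \cite[Th.~1.1 and Prop.~3.1]{RS19}: torsion units of $V(\Z\tilde G)$ of order prime to $p$ are rationally conjugate to elements of $\tilde G$; the only involution of $V(\Z\tilde G)$ is $J$; and a unit of order $n$ has an image of order $n/\gcd(2,n)$.

Let $U$ be a finite subgroup of $V(\Z\tilde G)$. We may assume $J\in U$, so $\bar U=U/\langle J\rangle$. By Theorem~1 every $p$-singular element of $U$ is $z$ or $Jz$ with $z$ of order $p$. The classes of elements of order $p$ in $\tilde G$ and in $G$ correspond bijectively. So by Lemma~\ref{basic}, for $x\in\tilde G$ of order $p$ we have $z\sim x$ if and only if $\bar z\sim\bar x$. Let $Q$ be a Sylow $p$-subgroup of $U$.

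Suppose $O_p(U)\neq1$. Then $\bar U=\bar Q\rtimes A$ as in Proposition~\ref{normal}. The preimage of $A$ in $U$ is a central extension of a cyclic group by $\langle J\rangle$ with only one involution. So it is cyclic, say generated by $c$. By Proposition~\ref{normal}, $c$ is rationally conjugate to a preimage $t\in\tilde G$ of $\tau(\bar c)$. Send $c$ to $t$, and send $z\in Q$ to the unipotent preimage of $\iota(\bar z)$. This defines a homomorphism $U\to\tilde G$ fixing $J$. It is class-preserving, since every element of $U$ lies in $Q\langle J\rangle$ or in a conjugate of $\langle c\rangle$.

Suppose $O_p(U)=1$ and let $\Theta$ be the natural representation of $\tilde G$. As in the proof of Theorem~2, $\sigma=\Theta^U$ is an embedding $U\to\tilde G$ with $h\sim\sigma(h)$ for all $p$-regular $h$. It fixes $J$ and so induces an embedding $\bar U\to G$. If $Q\neq1$, Lemma~\ref{adjust} shows that $\sigma$ becomes class-preserving after conjugation by an element of $\GL(2,q)$. In all cases Lemma~\ref{criterion} finishes the proof. \qed

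\bigskip\noindent
{\bf Remark:} The proofs of Propositions~\ref{support} and \ref{section} use only the properties of $R$, $C$ and $W$ listed at the beginning of this section. They may therefore serve as a supplement to the HeLP-method for other groups with such Sylow subgroups. Our theorems concern conjugacy in $\Q G$ only. We have not decided whether the finite $p$-subgroups of $V(\Z G)$ are conjugate into $G$ already in the group ring over the $p$-adic integers.

\end{document}
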